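\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}

\title[H\"older stability without geometric assumptions]{H\"older stability without geometric assumptions for the inverse problem for the wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the recovery of a Riemannian metric and a density, and in particular of a wave speed, from the hyperbolic Dirichlet-to-Neumann map. We prove that this problem is H\"older stable at every real analytic medium. The competing medium is only required to be bounded in $C^k$, the measurement time is optimal, and arbitrary trapping and conjugate points are allowed. Similarly, $O(|\log\delta|^n)$ eigenpairs, known with error $\delta$ on any open set, determine a closed analytic $n$-manifold with error $\delta^\theta$. The effect is nonlinear and comes from a coercive quadratic identity. We also show that analyticity cannot be replaced by smoothness, and that in general the exponent cannot exceed $1/2$.
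\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact connected domain, with smooth nonempty boundary, in a real analytic manifold of dimension $n\ge2$. By a \emph{medium} we mean a pair $G=(g,\mu)$ of a Riemannian metric and a positive function. We write $\Delta_Gu=\mu^{-1}\operatorname{div}_g(\mu\nabla_gu)$ and $dm=\mu\,dV_g$, and consider
\begin{equation}\label{wave}
\p_t^2u-\Delta_Gu=0\ \text{ in }(0,T)\times M,\qquad u|_{(0,T)\times\p M}=f,\qquad u|_{t=0}=\p_tu|_{t=0}=0.
\end{equation}
The Dirichlet-to-Neumann map $\Lambda_G$ takes $f$ to the flux $\mu\,\p_{\nu_g}u\,dS_g$, which we regard as a function by fixing a measure on $\p M$. A wave speed $c$ on $M\subset\R^n$ corresponds to $G=(c^{-2}dx^2,c^{n-2})$. In that case $\Delta_G$ is $c^2$ times the Euclidean Laplacian and the flux is the Euclidean normal derivative.

Let $\norm{\cdot}_s$ be the operator norm from $H^s$ to $L^2$ on $(0,T)\times\p M$, taken over smooth $f$ vanishing near $t=0$. Diffeomorphisms fixing $\p M$ pointwise do not change $\Lambda_G$, so we set
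\[
\dist(\tilde G,G)=\inf_\Phi\norm{\Phi^*\tilde G-G}_{C^2(M)},
\]
where $\Phi$ runs over such diffeomorphisms of class $C^3$. The Boundary Control (BC) method \cite{Bel,BK,KKL} shows that $\Lambda_G$ determines a smooth medium up to a diffeomorphism of this kind whenever
\begin{equation}\label{time}
T>2\max_{x\in M}d(x,\p M).
\end{equation}
Here $d$ is the distance of $g$, and the threshold is sharp by finite speed of propagation. We are concerned with the corresponding stability problem:
\begin{itemize}
\item[(SP)] Bound $\dist(\tilde G,G)$ in terms of $\norm{\Lambda_{\tilde G}-\Lambda_G}_s$, for $\tilde G$ in a bounded subset of $C^k$.
\end{itemize}

Liu and Oksanen \cite{LO} proved that, under stable observability, each Fourier mode of $c^{-2}$ depends on the data in a Lipschitz way. Their constant grows exponentially with the frequency, so the resulting estimate for $c$ itself is logarithmic. To our knowledge, all H\"older estimates for (SP) restrict the geodesic flow, and in general geometry only logarithmic stability has been expected, see \cite{AG,Lu}. The reason is that a rapidly oscillating perturbation may be unable to scatter any wave from the boundary back to the boundary. The linearized problem is then unstable.

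We show that, nevertheless, the nonlinear problem is H\"older stable at every analytic medium, whatever its geometry. We also show that the expected failure of H\"older stability does occur at smooth media.

\subsection{Statement of the main results}

\begin{theorem}\label{main}
There is $k=k(n)$ with the following property. Let $G$ be real analytic near $M$, let $T$ satisfy \eqref{time}, let $s\ge1$, and let $\mathcal U$ be a set of smooth media that is bounded in $C^k(M)$. Then there are a $C^0$ neighborhood $\mathcal V$ of $G$ and $C,\theta>0$ such that
\begin{equation}\label{holder}
\dist(\tilde G,G)\le C\norm{\Lambda_{\tilde G}-\Lambda_G}_s^\theta,\qquad\tilde G\in\mathcal U\cap\mathcal V.
\end{equation}
\end{theorem}

No analyticity is required of $\tilde G$ or of $\p M$. For instance, $M$ may be the complement of an arbitrarily small ball in any closed analytic manifold.

\begin{corollary}\label{cor}
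If $\mathcal U$ is a compact set of media in $C^\infty(M)$, then \eqref{holder} holds for all $\tilde G\in\mathcal U$. If, moreover, $M\subset\R^n$ and the media are given by wave speeds, then
\[
\norm{\tilde c-c}_{L^\infty(M)}\le C\norm{\Lambda_{\tilde c}-\Lambda_c}_s^\theta .
\]
\end{corollary}

The method also applies to Gel'fand's problem with finite spectral data. On a closed manifold, let $\vp_0,\vp_1,\dots$ be a real orthonormal basis with $-\Delta_G\vp_b=\omega_b^2\vp_b$ and $0=\omega_0\le\omega_1\le\dots$, and define $\dist$ using all diffeomorphisms.

\begin{theorem}\label{spectral}
Let $G$ be an analytic medium on a closed connected analytic manifold $N$, and let $O\subset N$ be open and nonempty. Let $\mathcal U$ be a $C^k$ bounded set of smooth media that coincide with $G$ on $O$. There are a $C^0$ neighborhood $\mathcal V$ of $G$ and $C,\theta>0$ such that if $0<\delta<1/2$, $\tilde G\in\mathcal U\cap\mathcal V$ and
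\[
|\tilde\omega_b-\omega_b|+\norm{\tilde\vp_b-\vp_b}_{L^2(O)}\le\delta\quad\text{whenever }\omega_b\le\log(1/\delta),
\]
then $\dist(\tilde G,G)\le C\delta^\theta$.
\end{theorem}

By Weyl's law, $J$ eigenpairs therefore give the accuracy $C\exp(-J^{1/n}/C)$.

These estimates are centered at $G$. Our proofs are by contradiction and give no values for $C$ and $\theta$. The next theorem shows that the centering and the regularity assumption on $G$ cannot simply be removed.

Let $M$ be a smooth compact domain in a flat torus $\T$; this includes Euclidean domains. We index wave speeds by $\rho=c^{-2}$. For an interior point $x_0$ put
\[
\mathcal D=\{e\in S^{n-1};\ x_0+te\in\p M\text{ for some }0\le t\le T-d(x_0,\p M)\}.
\]

\begin{theorem}\label{unstable}
Suppose that there is $\zeta\ne0$ such that $e+e'\notin\R\zeta$ for all $e,e'\in\mathcal D$. Then there are a ball $B$ about $x_0$ and a neighborhood $\mathcal N$ of $1$ in $\{\rho\in C^\infty(M);\ \rho=1\text{ outside }B\}$ with the following properties.
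\begin{enumerate}
\item[(i)] For all $\rho\in\mathcal N$ and $k\ge2$ there are smooth $\rho_m^\pm\to\rho$ in $C^k$ such that $\norm{\rho_m^+-\rho_m^-}_{L^\infty}\ge m^{-k-1}$ and $\norm{\Lambda_{\rho_m^+}-\Lambda_{\rho_m^-}}_1=O(m^{-\infty})$.
\item[(ii)] If $\norm{\tilde\rho-\rho}_{L^\infty}\le C\norm{\Lambda_{\tilde\rho}-\Lambda_\rho}_3^\theta$ for all $\tilde\rho$ in a $C^\infty$ neighborhood of $\rho$ in $\mathcal N$, then $\theta\le1/2$. For $\rho$ in a residual subset of $\mathcal N$, no such estimate holds with $\theta>0$.
\end{enumerate}
\end{theorem}

The hypothesis holds at the center of an equilateral triangle with rounded corners, if $T$ is slightly above the threshold \eqref{time}. Indeed, $\mathcal D$ then consists of three short arcs about the normals. It also holds for any prescribed $T$ if $M$ is $\T$ with a small enough ball about a point $z$ removed, and $x_0$ lies on no line through two lifts of $z$. In this case $\mathcal D$ is close to a finite set without antipodal pairs.

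We outline the proof of Theorem \ref{main}. Suppose that the media differ by $\e$ and the data by $O(\e^\infty)$. The BC method gives an operator $U$ that intertwines the two Laplacians and is local, up to errors $O(\e^\infty)$. Its kernel solves an ultrahyperbolic equation. Testing the kernel against solutions of a Goursat problem, we find that the perturbation is concentrated at frequencies much larger than $\log(1/\e)$. We then test it against an exact solution that behaves like $d(x,y)^4$. In the resulting identity the linear term vanishes and the quadratic term is positive definite at high frequencies. This gives a contradiction.

\subsection{Previous literature}

Stability without a modulus of continuity is due to Anderson, Katsuda, Kurylev, Lassas and Taylor \cite{AKKLT}. Double logarithmic estimates for general manifolds are proved in \cite{BKL,BILL,Lu}. Those estimates are uniform over classes of bounded geometry, which by Theorem \ref{unstable}(i) is impossible for \eqref{holder}.

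H\"older stability was proved near generic simple metrics, including the analytic simple ones, by Stefanov and Uhlmann \cite{SU}, see also \cite{Mon}. Stefanov, Uhlmann and Vasy \cite{SUV} assume a convex foliation, and Bao and Zhang \cite{BZ} treat certain caustics. Arnaiz and Guillarmou \cite{AG} recover a potential or a conformal factor from infinite time data when the trapped set is hyperbolic, the boundary is strictly convex and there are no conjugate points. They suggest that H\"older stability fails in general, and Theorem \ref{unstable} confirms this for finite time data. For general instability mechanisms see \cite{KRS}. The H\"older estimates of \cite{Car} concern finite dimensional analytic families, whereas our competitors fill a ball in $C^k$.

Several ingredients are borrowed. The operator $W^*W$ below is the connecting operator of the BC method, also used in \cite{LO}. Section \ref{sec_uc} follows Tataru's proof of unique continuation \cite{Tat}. Estimates with exponentially small low frequency remainders are due to Laurent and L\'eautaud \cite{LL}; we include a proof since we need uniformity in the metric.

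For the Calder\'on problem with exact data, Mu\~noz-Thon and Stefanov \cite{MS} fix the gauge by a harmonic embedding, and our gauge is an analogue of theirs. Near the Euclidean metric they also show that low frequencies of the perturbation are quadratically small, see also \cite{Lin}. Finally, our quadratic identity was suggested by the sign of the Burnett coefficient in periodic homogenization \cite{COV}.

\section{An intertwining operator from the Boundary Control method}\label{sec_bc}

Suppose that Theorem \ref{main} fails. Then there are $G_j\in\mathcal U$, converging uniformly to $G$, such that
\[
D_j:=\dist(G_j,G)>0,\qquad D_j\to0,\qquad\norm{\Lambda_{G_j}-\Lambda_G}_s\le D_j^{\,j}.
\]
We put $\delta=D_j^{\sqrt j}$ and $\ell=\log(1/\delta)$. In Sections \ref{sec_bc}--\ref{sec_uc} most objects are sequences in $j$, and we usually omit the index. Estimates hold for large $j$, with constants $c,C>0$ independent of $j$. An estimate proved for all sequences obeying given bounds holds uniformly, since we may choose the worst case for each $j$.

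Let $X$ be a neighborhood of $M$ in which $G$ is analytic. After shrinking $X$, we embed it in a closed connected $n$-manifold $N$, extend $G$ smoothly, and put $O=N\setminus M$. On $N$ we write $\Delta=\Delta_G$ and $E(t)=\cos(t\sqrt{-\Delta})$. The inner product of $L^2(dm)$ is $(\cdot,\cdot)$, and $\omega_b,\vp_b$ are as above. The objects $\Delta_j$, $E_j$ and $(\cdot,\cdot)_j$ correspond to $G_j$. The next lemma is proved in the appendix.

\begin{lemma}\label{extension}
Given $k_1$, let $k$ be large enough. After a pullback and a change of size $O(\delta)$ in $C^2(M)$, the media $G_j$ extend by $G$ to media on $N$ that are bounded in $C^{k_1}$ and converge to $G$. Moreover, for some $s_0\ge1$,
\[
\norm{(E_j(t)-E(t))\psi}_{L^2(O)}\le\delta^8\norm\psi_{H^{s_0}},\qquad\psi\in C_0^\infty(O),\ |t|\le T.
\]
\end{lemma}

We take $k_1$ large, depending only on $n$.

\subsection{Tame test functions}

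For the moment, let $\e\to0$ be any positive sequence such that
\[
L:=\log(1/\e)=o(\ell).
\]
A quantity is \emph{negligible} if it is $O(\e^p)$ for all $p$. For example, $e^{-c\ell}$ is negligible.

A sequence $f$ with $\norm f_{L^2}\le L^C$ is \emph{band limited} for $\Delta_j$ if for every $p$ there is $A$ such that $\norm{1_{(AL,\infty)}(\sqrt{-\Delta_j})f}_{L^2}=O(\e^p)$. The same definition is used for $\Delta$.

A sequence of smooth functions $F$, supported in a fixed compact subset of $X$ or of $X\times X$, is \emph{tame} if, in fixed analytic charts and for some $C$,
\[
|\p^\alpha F|\le L^C(CL)^{|\alpha|},\qquad|\alpha|\le L/C.
\]
We use the following facts.
\begin{enumerate}
\item[(T1)] Products and analytic differential operators preserve tameness. Indeed, by Leibniz' rule, multiplication by a fixed analytic function is bounded in the norms $\max_{|\alpha|\le q}(CL)^{-|\alpha|}\sup|\p^\alpha F|$, uniformly for $q\le L$ and large $C$.
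\item[(T2)] There are tame cutoff functions and partitions of unity that are also bounded in each $C^l$, see \cite[Theorem 1.4.2]{Hor}.
\item[(T3)] If $\chi$ is tame and $\omega_b\le AL$, then $\chi\vp_b$ is tame. To estimate $\p^\alpha\vp_b$, apply the interior analytic estimates for $\p_t^2+\Delta$ to the solution $e^{\omega_bt}\vp_b(x)$, on balls of radius $c|\alpha|/L$.
\item[(T4)] If $f$ is tame, then for every $p$ there is $A$ such that $\sum_{\omega_b>AL}\omega_b^2|(f,\vp_b)|=O(\e^p)$. This follows from Weyl's law and the bound $\norm{\Delta^qf}_{L^2}\le L^{C'}(C'L)^{2q}$ for $q=\lfloor L/2C\rfloor$. In particular, $f$ is band limited for $\Delta$.
\end{enumerate}

Let $S_\tau=e^{\p_t^2/2\tau}$, that is, convolution in time with $(\tau/2\pi)^{1/2}e^{-\tau t^2/2}$. We call $u(t,x)$ \emph{faint} in an open set if $S_\ell u=O(e^{-c\ell})$ in $L^2$ on each compact subset, with $c$ depending on the subset. We prove the following in Section \ref{sec_uc}.

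\begin{proposition}\label{uc}
Let $G_j\to G$ in $C^3(N)$; the constant sequence is allowed. Let $B\subset N$ be open and $\norm w_{L^2},\norm\psi_{L^2}\le L^C$. Suppose that $E_j(t)w$ is faint in $(-T_1,T_1)\times B$, and that $\psi$ is supported in a fixed compact subset of $\{d(\cdot,B)<T_1\}$. If $w$ or $\psi$ is band limited for $\Delta_j$, then $(w,\psi)_j$ is negligible.
\end{proposition}

\subsection{Construction of the operator}

For $F\in L^2((-T/2,T/2);H_0^{s_0}(O))$ let $WF=\int E(t)F(t)\,dt\in L^2(dm)$, and define $W_j$ in the same way. The identity $2E(t)E(t')=E(t+t')+E(t-t')$ and Lemma \ref{extension} give $\norm{W_j^*W_j-W^*W}\le C\delta^8$. The square root of nonnegative operators is $\frac12$-H\"older in norm, so $\norm{|W_j|-|W|}\le C\delta^4$.

Write the polar decompositions as $W=I|W|$ and $W_j=I_j|W_j|$, and define the contraction
\[
U=I_jI^*:L^2(dm)\to L^2(dm_j).
\]
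Then $UW-W_j=I_j(|W|-|W_j|)$ and $U^*W_j-W=I(|W_j|-|W|)$. Take for $F$ the product of $\delta^{-1}\psi$ and the indicator function of a time interval of length $\delta$. We obtain
\begin{equation}\label{star}
\norm{UE(t)\psi-E_j(t)\psi}_{L^2}+\norm{U^*E_j(t)\psi-E(t)\psi}_{L^2}\le C\delta\norm\psi_{H^{s_0}}
\end{equation}
for $\psi\in C_0^\infty(O)$ and $|t|<T/2$. Since $S_\ell E_j(t)=e^{\Delta_j/2\ell}E_j(t)$, duality and interpolation between $H^{-s_0}$ and $H^1$ show that, for $\norm f_{L^2}\le L^C$,
\begin{equation}\label{faint}
E_j(t)Uf-E(t)f\ \text{ and }\ E(t)U^*f-E_j(t)f\ \text{ are faint in }(-\tfrac T2,\tfrac T2)\times O.
\end{equation}

\begin{lemma}\label{intertwine}
Let $\psi_b=1_{[0,\omega_b+1]}(\sqrt{-\Delta_j})U\vp_b$. For every $A$, the functions $\psi_b-U\vp_b$ and $(\Delta_j+\omega_b^2)\psi_b$ are negligible in $L^2$, uniformly for $\omega_b\le AL$. So is $U1-1$. For fixed $b$, the sequence $\psi_b$ is bounded in $H^{k_1}$ and converges to $\vp_b$, and $\psi_b-\vp_b$ is negligible in $L^2(O)$.
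\end{lemma}

\begin{proof}
Choose $t_0>0$ with $T/2-t_0>\max d(\cdot,O)$. For $0\le t_1\le t_0$ and $\norm f_{L^2}\le1$, let $w=E(t_1)U^*f-U^*E_j(t_1)f$. By \eqref{faint} and the addition formula, $E(t)w$ is faint in $\{|t|<T/2-t_0\}\times O$. Proposition \ref{uc} shows that $(w,\vp_b)$ is negligible. As $f$ is arbitrary, $(\cos t_1\omega_b-E_j(t_1))U\vp_b$ is negligible in $L^2$, uniformly in $t_1$. The first claim now follows from the spectral theorem and the elementary inequality
\[
\int_0^{t_0}(\cos t\omega-\cos t\omega')^2dt\ge c\min\Big(1,\frac{|\omega^2-\omega'^2|}{1+\omega+\omega'}\Big)^2,\qquad\omega,\omega'\ge0.
\]

By \eqref{star}, $Uf-f=O(\delta)\norm f_{L^2}$ in $H^{-s_0}(O)$. By the case $b=0$ and Poincar\'e's inequality, $U1$ is constant up to a negligible error. Hence $U1-1$ is negligible. The $H^{k_1}$ bound is elliptic regularity, and interpolation gives the claim on $O$.

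Finally, \eqref{star} gives $Uf\to f$ for $f=E(t)\psi$. These functions span a dense subspace by \eqref{time} and unique continuation. Thus $U\vp_b\to\vp_b$.
\end{proof}

By Lemma \ref{intertwine} and (T4), $Uf$ is band limited for $\Delta_j$ whenever $f$ is tame.

\subsection{Locality}

For a function $F$ on $N\times N$ put $F_b(x)=(F(x,\cdot),\vp_b)$. We pair $F$ with the kernel of $U-1$ by setting
\[
R(F)=\sum_b(U\vp_b-\vp_b,F_b)_j .
\]
Weyl's law gives $|R(F)|\le C\sup_x\norm{F(x,\cdot)}_{C^{2n}}$. Expanding $F$ in $y$ or in $x$ and using \eqref{star} with $t=0$, we also get, for a fixed $l$,
\begin{equation}\label{exterior}
|R(F)|\le C\delta\norm F_{C^l}\quad\text{if }\supp F\subset O\times N\text{ or }\supp F\subset N\times O.
\end{equation}

\begin{lemma}\label{local}
If $F$ is tame and vanishes in a fixed neighborhood of $\diag M=\{(x,x);\,x\in M\}$, then $R(F)$ is negligible.
\end{lemma}

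\begin{proof}
By (T2) and \eqref{exterior}, we may assume that $F$ is supported near a point $(x_0,y_0)$ with $x_0\ne y_0$. Expand $F$ in a Fourier series in $x$ on a small coordinate cube. The frequencies above $AL$ contribute $O(\e^p)$ if $A$ is large, and there are $O(L^n)$ other terms. So it is enough to show that $(Uf,f')_j$ is negligible when $f$ is tame and supported near $y_0$, and $f'$ is bounded and supported near $x_0$.

The functions $d(x_0,\cdot)$ and $d(y_0,\cdot)$ cannot agree on an open set, because outside the cut locus the value and the gradient of $d(x_0,\cdot)$ determine $x_0$. The open set $\{z\in O;\ d(x_0,z)<T/2\}$ is nonempty. Hence there are $z\in O$ and $T_1<T/2$ such that $T_1$ lies strictly between $d(x_0,z)$ and $d(y_0,z)$. Let $B$ be a small ball about $z$.

If $d(x_0,z)<T_1<d(y_0,z)$, then $E(t)f=0$ in $(-T_1,T_1)\times B$. By \eqref{faint}, Proposition \ref{uc} applies to $G_j$ with $w=Uf$ and $\psi=f'$. In the other case $E_j(t)f'=0$ there, and the proposition applies to $G$ with $w=U^*f'$ and $\psi=f$.
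\end{proof}

\subsection{Choice of the gauge}

Fix $\nu_0$ so that $\iota=(\vp_1,\dots,\vp_{\nu_0})$ embeds $N$ in $\R^{\nu_0}$. Let $g_\iota=\sum d\vp_\nu^2$ be the induced metric, and let $\pi$ be the nearest point projection onto $\iota(N)$.

Apply Lemma \ref{intertwine} with $\e=D_j$ and interpolate. We see that $(\psi_1,\dots,\psi_{\nu_0})-\iota$ tends to zero in $C^{k_1-n}(N)$ and is $O(D_j^\infty)$ in $C^{k_1-n}(\bar O)$. Subtracting an extension of its restriction to $\bar O$, we get a map
\[
\Psi=(\psi_1,\dots,\psi_{\nu_0})+O(D_j^\infty),\qquad\Psi=\iota\text{ on }O.
\]
Then $\Phi=\iota^{-1}\circ\pi\circ\Psi$ is a diffeomorphism of $N$. It fixes $O$ and tends to the identity in $C^{k_1-n}$.

We push $G_j$, $\psi_b$, $\Psi$ and the values of $U$ forward by $\Phi$, and keep the notation. All the statements above remain true, with a smaller $k_1$. In addition we now have $\pi\circ\Psi=\iota$, so $\Psi-\iota$ is normal to $\iota(N)$. With $r_b=\psi_b-\vp_b$, this gives
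\begin{equation}\label{gauge}
\sum_{\nu=1}^{\nu_0}r_\nu\,d\vp_\nu=O(D_j^\infty)\quad\text{in }C^1(N).
\end{equation}

Let $\nabla$ be the connection of $g$ and let $h=g_j^{-1}-g^{-1}$. Then
\[
Vf:=(\Delta_j-\Delta)f=h:\nabla^2f+\beta\cdot\nabla f,\qquad\beta=\operatorname{div}h+h\,d\log\mu+g_j^{-1}d\log\frac{dm_j}{dm}.
\]
Both $h$ and $\beta$ are supported in $M$. From now on we take
\[
\e=\norm h_{H^{-1}(N)}+\norm\beta_{H^{-1}(N)},\qquad\eta=1/20.
\]
If $k_1$ is large, interpolation and the formula for $\beta$ give
\begin{equation}\label{small}
\norm h_{C^2}+\norm\beta_{C^1}+\norm{G_j-G}_{C^2}\le C\e^{1-\eta}.
\end{equation}
Therefore $D_j\le C\e^{1-\eta}+C\delta$, and so $\e\ge D_j^2$. Consequently $L=o(\ell)$, as was required, and the right-hand side of \eqref{gauge} is negligible.

\section{Stability at an analytic medium}

Let $P=\Delta_x-\Delta_y$. If $K$ is tame and vanishes to third order on the diagonal, then
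\begin{equation}\label{identity}
R(PK)+R(V_xK)\ \text{ is negligible.}
\end{equation}
Indeed, $(P+V_x)K$ vanishes on the diagonal, so the expression equals $\sum_b(U\vp_b,(\Delta_j+\omega_b^2)K_b)_j$. The terms with $\omega_b\le AL$ are negligible by Lemma \ref{intertwine}. By (T4), the sum of the others is $O(\e^p)$ for large $A$.

\subsection{The low frequencies}

\begin{lemma}\label{goursat}
Let $F$ be tame and vanish to second order on the diagonal. Then there is $K$, vanishing to third order on the diagonal, such that $\e^\eta K$ is tame and $R(PK)=R(F)+O(\e^3)$.
\end{lemma}

\begin{proof}
By Lemma \ref{local} we may assume that $F$ is supported near $(x_0,x_0)$, where $x_0\in M$. Choose $z\in O$ outside the cut locus of $x_0$ and close to a boundary point nearest to $x_0$. The minimizing geodesic from $z$ to $x_0$ then stays in $X$. Polar coordinates about $z$ give analytic coordinates $x=(x_1,x')$ near a closed box $[a_0,a_1]\times B'$. The point $x_0$ is in the interior of the box, the face $\{x_1=a_0\}$ lies in $O$, and $g=dx_1^2+g'(x,dx')$.

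Put $y=x+v$, $v=(v_1,v')$, $\varrho=\mu\sqrt{\det g}$ and $w=(\varrho(x)\varrho(y))^{-1/2}$. Conjugation by $w$ removes the first order derivatives in $x_1$ and $y_1$. In the variables $(x,v)$ we therefore have
\[
w^{-1}Pw=-2\p_{x_1}\p_{v_1}+P',
\]
where $P'$ is an analytic second order operator that does not contain $\p_{v_1}$. The coefficients of the second derivatives in $v'$ are the entries of $g'^{-1}(x)-g'^{-1}(x+v)$. Hence $P'$ lowers the order of vanishing on $\{v=0\}$ by at most one. The operator
\[
JF(x,v)=\frac12\int_0^{v_1}\!\!\int_{x_1}^{a_1}F(t,x',t',v')\,dt\,dt'
\]
raises this order by one and is a right inverse of $-2\p_{x_1}\p_{v_1}$. Thus
\[
K'=\sum_{i<q}J(-P'J)^i(w^{-1}F)
\]
vanishes to third order on $\{v=0\}$, and
\[
P(wK')=F-w(-P'J)^q(w^{-1}F).
\]
Moreover, $K'$ vanishes near all faces of the box except $\{x_1=a_0\}$.

For constants $0<\kappa\le1\le A_0\le A_1$, consider the norms
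\[
|F|_p=\max_{|\alpha|+i\le p}\ \sup\ e^{-\kappa L(a_1-x_1)-A_1L|v_1|}\frac{|\p_{x,v'}^\alpha\p_{v_1}^iF|}{(A_0L)^{|\alpha|}(A_1L)^i},
\]
where $x$ is in the box and $|v|\le r_0$. Fix $A_0$ large and $c$ small, so that $|w^{-1}F|_{cL}\le L^C$.

Integration in $x_1$ gains the factor $(\kappa L)^{-1}$, either from the weight or by cancelling a derivative. In the same way, integration in $v_1$ gains $(A_1L)^{-1}$. As in (T1), $|P'F|_{p-2}\le C(A_0L)^2|F|_p$ for $p\le cL$, with $C$ independent of $\kappa$ and $A_1$. Thus
\[
|P'JF|_{p-2}\le\frac{CA_0^2}{\kappa A_1}|F|_p .
\]
Choose $\kappa$ with $\kappa(a_1-a_0)\le\eta/2$, let $q=\lfloor cL/4\rfloor$, and then choose $A_1$ large. We get
\[
|K'|_{cL/2}\le L^C,\qquad|(P'J)^q(w^{-1}F)|_{cL/2}\le\e^4.
\]
Finally choose $r\le r_0$ with $A_1r\le\eta/2$. For $|v|\le r$ the exponential weight is at least $\e^\eta$.

Let $K=\chi_1(x_1)\chi_2(v)wK'$, with tame cutoffs as follows. The function $\chi_2$ is supported in $|v|<r$ and equals one near $0$. The function $\chi_1$ vanishes near $a_0$ and equals one near the part of the box that meets $M$. Then $\e^\eta K$ is tame. Furthermore, $PK-F$ is the sum of a term that is $O(\e^3)$ in $C^{2n}$ and of $\e^{-\eta}$ times a function to which Lemma \ref{local} applies.
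\end{proof}

\begin{proposition}\label{gap}
Let $A>0$ and $\Pi=1_{[0,2AL]}(\sqrt{-\Delta})$. Uniformly for $\omega_b\le AL$,
\begin{equation}\label{gapest}
\norm{\Pi r_b}_{H^2}+\norm{(\Delta+\omega_b^2)r_b+V\vp_b}_{L^2}=O(\e^{3/2}).
\end{equation}
\end{proposition}

\begin{proof}
Let $0\le p\le1$, and suppose that for every $A$ we have $\norm{r_b}_{L^2}=O(\e^p)$ when $\omega_b\le AL$. This is true for $p=0$. We claim that then
\begin{equation}\label{RF}
R(F)=O(\e^{p+1-3\eta})\quad\text{for all tame }F.
\end{equation}

Define a vector field $Y$ by $g_\iota(Y,\cdot)=d_yF(x,x)$, and let
\[
F^0(x,y)=F(x,x)+\sum_{\nu=1}^{\nu_0}(Y\vp_\nu)(x)\,(\vp_\nu(y)-\vp_\nu(x)).
\]
Since $U1-1$ and \eqref{gauge} are negligible, so is $R(F^0)$. By \eqref{exterior} the same holds for $R(\chi(y)F^0)$, where $\chi$ is a tame cutoff equal to one near $M$ and near the projections of $\supp F$. The function $F-\chi(y)F^0$ is tame and vanishes to second order on the diagonal. Let $K$ be the function that Lemma \ref{goursat} associates with it. By \eqref{identity} and (T4), for a large $A'$,
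\[
R(F)=-\sum_{\omega_b\le A'L}(r_b,VK_b)_j+O(\e^3).
\]
By \eqref{small}, $\norm{VK_b}_{L^2}\le\e^{1-2\eta}L^C$. This proves \eqref{RF}.

Now take $F=(\chi\vp_a)(x)(\chi\vp_b)(y)$ with $\omega_a\le2AL$, which is tame by (T3). We remove the cutoffs using \eqref{exterior} and change the measure using \eqref{small}. This gives $(r_b,\vp_a)=O(\e^{p+1-3\eta})$, and hence
\begin{equation}\label{low}
\norm{\Pi r_b}_{H^2}=O(\e^{p+1-4\eta}).
\end{equation}
By Lemma \ref{intertwine}, up to an error that is negligible in $L^2$,
\[
(\Delta+\omega_b^2)r_b=-V\psi_b=-V\vp_b-Vr_b .
\]
On the range of $1-\Pi$, the inverse of $\Delta+\omega_b^2$ is uniformly bounded from $L^2$ to $H^2$. Since $\norm{\psi_b}_{H^2}\le CL^2$, we obtain $\norm{(1-\Pi)r_b}_{H^2}=O(\e^{1-2\eta})$.

The case $p=0$ thus yields $\norm{r_b}_{H^2}=O(\e^{4/5})$ for every $A$. It follows that $Vr_b=O(\e^{7/4})$ in $L^2$. It also follows that \eqref{low} holds with $p=4/5$, and this completes the proof.
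\end{proof}

The inverse used above is also uniformly bounded from $H^{-1}$ to $H^1$. So \eqref{gapest} implies
\begin{equation}\label{rb}
\norm{r_b}_{H^1}\le C\norm{V\vp_b}_{H^{-1}}+C\e^{3/2}\le C\e(1+\omega_b)^C,\qquad\omega_b\le AL.
\end{equation}
Since $\Pi r_b=o(\e)$ and $L\to\infty$, we get
\begin{equation}\label{rweak}
\norm{r_b}_{L^2}=o(\e)\quad\text{for each fixed }b.
\end{equation}
By \eqref{gapest}, $V\vp_b=o(\e)$ in $H^{-2}$. Thus any weak limit point of $(h,\beta)/\e$ in $H^{-1}$ gives a differential operator that annihilates all eigenfunctions, and is therefore zero. By Rellich's theorem,
\begin{equation}\label{hweak}
\norm h_{H^{-2}}+\norm\beta_{H^{-2}}=o(\e).
\end{equation}

\subsection{A quadratic identity}

The following test function is built from Hadamard's coefficients.

\begin{lemma}\label{hadamard}
Near $\diag M$ there is a solution of $PK^0=0$ that is the product of $d(x,y)^4$ and a positive analytic function.
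\end{lemma}

\begin{proof}
Let $\sigma=d(x,y)^2/4$ and $\mathcal Tu=(\Delta\sigma)u+2\langle\nabla\sigma,\nabla u\rangle$, where the operators act in $y$. The heat coefficients $u_i(x,y)$ are the smooth solutions of
\[
(\mathcal T+i-n/2)u_i=\Delta u_{i-1},\qquad u_{-1}=0,\quad u_0(x,x)=1/\mu(x).
\]
They are symmetric in $(x,y)$. This is proved in \cite{Mor} for $\Delta_g$ plus a real potential, and conjugation by $\mu^{1/2}$ reduces our case to that one.

The function $u_0$ is analytic, and in normal coordinates $y=\exp_xv$ we have
\[
u_i(v)=u_0(v)\int_0^1t^{i-1}(u_0^{-1}\Delta u_{i-1})(tv)\,dt,\qquad i\ge1.
\]
Apply Cauchy's estimates on $i$ nested complex balls whose radii differ by $c/i$. This gives $|u_i|\le C^{i+1}i^{2i}/i!\le C_1^{i+1}i!$ in a fixed complex neighborhood of $\diag M$. With $h_i=(-\sigma)^i/i!$, the series $K^0=\sum_{i\ge0}h_{i+2}u_i$ therefore converges near $\diag M$, and it has the stated form.

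From $|\nabla\sigma|^2=\sigma$ we get $\Delta(h_lu)=h_l\Delta u-h_{l-1}(\mathcal T+l-1)u$. Hence
\[
\Delta_yK^0=-(1+n/2)\sum_{i\ge0}h_{i+1}u_i .
\]
Both $K^0$ and the right-hand side are symmetric, so $\Delta_xK^0=\Delta_yK^0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $K=\chi K^0$, where $\chi\ge0$ is a cutoff as in (T2) that equals one near $\diag M$. Then $K$ is tame, and $\norm{K_b}_{C^5}\le C_p(1+\omega_b)^{-p}$ for all $p$. By Lemma \ref{local}, $R(PK)$ is negligible, and by \eqref{identity} so is $R(V_xK)$. Truncate the latter sum by (T4), and change the measure by \eqref{small} and \eqref{rb}. For large $A$ we obtain
\begin{equation}\label{quad}
\sum_{\omega_b\le AL}(r_b,VK_b)=o(\e^2).
\end{equation}
By \eqref{rb} the terms are bounded by $C_p\e^2(1+\omega_b)^{-p}$. We may therefore evaluate them modulo $o(\e^2)$ for one $b$ at a time.

Let $\hat h=(1+\nabla^*\nabla)^{-1}h$ and $\hat\beta=(1+\nabla^*\nabla)^{-1}\beta$, and put $\hat Vf=\hat h:\nabla^2f+\hat\beta\cdot\nabla f$. The tensors $\hat h$ and $\hat\beta$ are $O(\e)$ in $H^1$, and by \eqref{hweak} they are $o(\e)$ in $L^2$. Leibniz' rule gives
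\[
\norm{(1-\Delta)\hat Vf-Vf}_{H^{-1}}=o(\e)\norm f_{C^5}.
\]
By \eqref{gapest} and \eqref{rweak}, $(1-\Delta)r_b=V\vp_b+o(\e)$ in $L^2$. Thus $r_b=\hat V\vp_b+o(\e)$ in $H^1$. Integrating by parts, we find that $(r_b,VK_b)$ equals, modulo $o(\e^2)$,
\[
\int_N\big\langle\nabla\hat h:\nabla^2\vp_b+\nabla\hat\beta\cdot\nabla\vp_b,\ \nabla\hat h:\nabla^2K_b+\nabla\hat\beta\cdot\nabla K_b\big\rangle\,dm .
\]
Here the brackets contract the derivatives that fall on $\hat h$ and $\hat\beta$.

We sum over all $b$ and use
\[
\sum_b\nabla^i\vp_b(x)\otimes\nabla^lK_b(x)=\nabla_y^i\nabla_x^lK(x,y)|_{y=x}.
\]
This vanishes when $i+l<4$, so all the terms containing $\hat\beta$ disappear. When $i=l=2$ it equals
\[
\kappa(x)(g_{pq}g_{rs}+g_{pr}g_{qs}+g_{ps}g_{qr}),
\]
where $\kappa\ge0$ on $N$ and $\kappa\ge c>0$ near $M$. Hence \eqref{quad} becomes
\[
\int_N\kappa\,\big(2|\nabla\hat h|^2+|\nabla\tr\hat h|^2\big)\,dm=o(\e^2).
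\]
In $O$ we have $(1+\nabla^*\nabla)\hat h=0$, so on compact subsets of $O$ the $H^1$ norm of $\hat h$ is at most $C\norm{\hat h}_{L^2}=o(\e)$. Altogether $\norm{\hat h}_{H^1}=o(\e)$, that is, $\norm h_{H^{-1}}=o(\e)$.

It remains to estimate $\beta$. Let $Y$ be a fixed smooth vector field. Evaluate \eqref{gauge} on $Y$ and apply $\Delta$. By \eqref{rweak}, $\sum_\nu(\Delta r_\nu)Y\vp_\nu=o(\e)$ in $H^{-1}$. By \eqref{gapest} the same is true of
\[
\sum_\nu(V\vp_\nu)Y\vp_\nu=g_\iota(\beta,Y)+\sum_\nu(h:\nabla^2\vp_\nu)Y\vp_\nu .
\]
Thus $\norm\beta_{H^{-1}}=o(\e)$. We have shown that $\e=o(\e)$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
If the first claim fails, there are $G_j\in\mathcal U$ with $\dist(G_j,G)>j\norm{\Lambda_{G_j}-\Lambda_G}_s^{1/j}$. A subsequence converges in $C^\infty$ to a medium $G_\infty$ with $\Lambda_{G_\infty}=\Lambda_G$. By the uniqueness theorem quoted in the introduction, $\Phi^*G_\infty=G$ for some smooth $\Phi$ fixing $\p M$. The sequence $\Phi^*G_j$ then contradicts Theorem \ref{main}.

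For wave speeds, suppose that $\kappa=\norm{\Phi^*\tilde G-G}_{C^2}$ is small. The Euclidean coordinates $x^i$ are harmonic for both $G$ and $\tilde G$. So $\Delta_{\Phi^*\tilde G}(\Phi^i-x^i)=O(\kappa)$ in $C^1$, and $\Phi^i=x^i$ on $\p M$. Schauder's estimates give $\Phi-\mathrm{id}=O(\kappa)$ in $C^2$. Comparing the metrics, we get $\tilde c\circ\Phi=c+O(\kappa)=c\circ\Phi+O(\kappa)$.
\end{proof}

The last argument also works locally for $M\subset\T$. Indeed, if $\tilde G$ and $\Phi^*\tilde G$ both tend to $G$, then every limit of $\Phi$ is an isometry fixing $\p M$, hence the identity. Thus Theorems \ref{main} and \ref{unstable} concern the same estimate.

\begin{proof}[Proof of Theorem \ref{spectral}]
Shrink $O$ to a ball, put $M=N\setminus O$ and $X=N$, and fix $T$ satisfying \eqref{time}. If the theorem fails, there are $G_j\to G$ with $D_j>0$ that satisfy its hypothesis with $\delta=D_j^{\sqrt j}$. Define $U\vp_b=\psi_b=\tilde\vp_b$ for $\omega_b\le\ell$, and $U\vp_b=0$ otherwise.

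By the min-max principle, the remaining frequencies of both media exceed $\ell/2$, and $S_\ell$ damps them by the factor $e^{-\ell/8}$. This gives \eqref{faint}. The conclusions of Lemma \ref{intertwine} hold as well. For the convergence, note that a limit point of $\psi_b$ is an eigenfunction of $\Delta$ with frequency $\omega_b$ that agrees with $\vp_b$ on $O$.

By the hypothesis and (T4), $R(F)$ is negligible for tame $F$ supported in $O\times N$. Apart from this case, \eqref{exterior} was used only to insert and remove the cutoff $\chi$ in Proposition \ref{gap}, and now we may take $\chi=1$ there. The rest of the proof is unchanged.
\end{proof}

\section{Stable unique continuation}\label{sec_uc}

In this section we prove Proposition \ref{uc}. We may assume that $\norm w_{L^2}\le1$, and we write $u=E_j(t)w$.

A point of $\R\times N$ is called \emph{quiet} if, for some $\alpha,c>0$, we have $S_{\alpha\ell}u=O(e^{-c\ell})$ in $L^2$ near that point. By the semigroup property and the decay of the Gaussian, $\alpha$ can be decreased at the expense of $c$. Hence a single $\alpha$ works on any compact set of quiet points. Since $S_{\alpha\ell}u=O(\ell)$ in $H^2_{loc}$, the bound then holds in $H^1$ too. Let $Z$ be the closed set of points that are not quiet.

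\begin{lemma}\label{normal}
If $F$ is smooth and $F|_Z$ has a local maximum at $p_0\in Z$, then $|d_xF|_g\le|\p_tF|$ at $p_0$.
\end{lemma}

\begin{proof}
Suppose not, and use coordinates centered at $p_0$. After scaling $F$ and possibly reversing time, $dF(p_0)=a\,dt+d\lambda$, where $\lambda(x)$ is linear, $|d\lambda|_g=1$ at $x=0$, and $0\le a<1$. Then $at+\lambda\le C_0(t^2+|x|^2)$ on $Z$ near $p_0$.

\emph{The weight.} For a large constant $b$ let
\[
\phi=\vartheta(x)+at-bt^2/2,\qquad\vartheta=\lambda+b\lambda^2/2-(2C_0+1)|x|^2.
\]
We have $\lambda^2\le\frac{1+a^2}2t^2+C(at+\lambda)^2$. It follows that, in a small product neighborhood $\Omega$ of $p_0$ depending on $b$,
\begin{equation}\label{convex}
\phi\le-(t^2+|x|^2)\quad\text{on }Z\cap\Omega .
\end{equation}

\emph{The Carleman estimate.} Fix $\gamma>1$ with $\gamma a^2<1$. For $\tau>0$ let $\tau'=\tau b/(\gamma-1)$ and $Q=S_{\tau'}$. Since $Qt=(t+\p_t/\tau')Q$,
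\[
Qe^{\tau\phi}(\p_t^2-\Delta_j)=P_\tau Qe^{\tau\phi},\qquad P_\tau=(\gamma\p_t-\tau\phi_t)^2-e^{\tau\vartheta}\Delta_je^{-\tau\vartheta}.
\]
In this paragraph gradients, adjoints and norms refer to $g_j$ and $dt\,dm_j$. Up to multiplication by a function of size $O(\tau)$, we have $P_\tau=P_++P_-$, where
\[
P_+=\gamma^2\p_t^2-\Delta_j+\tau^2(\phi_t^2-|\nabla\vartheta|^2),\qquad P_-=\tau(Y-Y^*),\qquad Y=\nabla\vartheta-\gamma\phi_t\p_t .
\]
For real $v\in C_0^\infty(\Omega)$, computing $[P_+,P_-]$ gives
\begin{align*}
2(P_+v,P_-v)\ge{}&4\tau\int\nabla^2\vartheta(\nabla v,\nabla v)+4\tau^3\int\big(\nabla^2\vartheta(\nabla\vartheta,\nabla\vartheta)-\gamma b\phi_t^2\big)v^2\\
&-\tau\norm{\nabla v}^2-C_b\tau(\norm{\p_tv}^2+\norm v^2).
\end{align*}
If $\Omega$ is small, then $\nabla^2\vartheta\ge b\,d\lambda^2-C_1g_j$ with $C_1$ independent of $b$. For large $j$, the coefficient of $v^2$ in the second integral is then at least $b(1-\gamma a^2)-C_1-1$. Moreover,
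\[
\norm{\nabla v}^2\le(P_+v,v)+\gamma^2\norm{\p_tv}^2+2\tau^2\norm v^2 .
\]
We fix $b$ large and conclude that, for large $\tau$ and $j$,
\[
\tau^3\norm v^2\le C\norm{P_\tau v}^2+C\tau\norm{\p_tv}^2 .
\]

Let $\chi\in C_0^\infty(\Omega)$ equal one near $p_0$, and let $u'=S_{\alpha\ell}u$. We apply the estimate to $Qe^{\tau\phi}\chi u'$, cut off in $t$ outside a neighborhood of the projection of $\supp\chi$. This cutoff causes errors of size $e^{-\kappa\tau}\norm{e^{\tau\phi}\chi u'}$ for some $\kappa>0$. By Plancherel's theorem, for every $c>0$ there is $\kappa>0$ such that $\norm{\p_tQf}\le c\tau\norm{Qf}+Ce^{-\kappa\tau}\norm f$. Therefore
\begin{equation}\label{carleman}
\norm{Qe^{\tau\phi}\chi u'}\le C\norm{e^{\tau\phi}[\p_t^2-\Delta_j,\chi]u'}+Ce^{-\kappa\tau}\norm{e^{\tau\phi}\chi u'}.
\end{equation}

Decrease $\kappa$ so that $t^2+|x|^2>\kappa$ on $\supp d\chi$, and let $0<\kappa_1<\kappa/8$. By \eqref{convex}, the compact sets $\supp\chi\cap\{\phi\ge\kappa_1\}$ and $\supp d\chi\cap\{\phi\ge-\kappa\}$ consist of quiet points. Choose $\alpha$ so that $u'=O(e^{-c\ell})$ in $H^1$ near them, and take $\tau=c'\ell$ with $c'$ small. Then \eqref{carleman} gives
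\begin{equation}\label{gain}
\norm{Qe^{\tau\phi}\chi u'}\le e^{-\kappa\tau/2}.
\end{equation}

\emph{Analytic continuation.} Let $B_0$ be a small ball about $x=0$ on which $|\vartheta|\le\kappa_1$. Put $\tau''=\tau'+\tau b$, and define the entire $L^2(B_0)$ valued function
\[
H(z)=\int e^{\tau''(zt-t^2/2)}(\chi u')(t,\cdot)\,dt .
\]
On $B_0$ we have
\[
Qe^{\tau\phi}\chi u'=(\tau'/2\pi)^{1/2}e^{\tau\vartheta-\tau't^2/2}H\big((\tau't+\tau a)/\tau''\big).
\]
By \eqref{gain}, $H=O(e^{-\kappa\tau/4})$ in $L^2$ on a real interval $I$ centered at $a\tau/\tau''\in[0,1)$. The interval does not depend on $\kappa_1$. We claim that $H$ is exponentially small in $L^2$ on a real interval about $0$. If $a=0$, this has just been shown.

Let $a>0$. We may assume that $I\Subset(0,1)$ and that $|t|\le a/b$ in $\Omega$. Then $\phi\ge\kappa_1$ at the points of $\Omega$ with $x\in B_0$ and $t\ge4\kappa_1/a$. On the rectangle $-r\le\operatorname{Re}z\le1$, $|\operatorname{Im}z|\le1$, we consequently have
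\[
\log\norm{H(z)}\le\tau''(r^2/2+4\kappa_1/a+o(1)),
\]
and the same bound holds for $H'$. For small $r$ and $\kappa_1$, interpolation gives $\log\norm H\le-\kappa\tau/12$ pointwise on $I$.

By Hopf's lemma, the harmonic measure of $I$ in the slit rectangle is at least $cr$ on $[-r/2,r/2]$, with $c$ independent of $r$. Choose first $r$ small and then $\kappa_1\ll r$. The two constants theorem proves the claim.

For real $t$ we have $S_{\tau''}(\chi u')(t)=(\tau''/2\pi)^{1/2}e^{-\tau''t^2/2}H(t)$. Also, $S_{\tau''}((1-\chi)u')$ is exponentially small near $p_0$. Hence $p_0$ is quiet, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{uc}]
Suppose that $Z$ contains a point with $|t|+d(x,z)<T_1$ for some $z\in B$. For small $r>0$, the function $(t^2+r^2)^{1/2}+(1+r)d(x,z)$ attains on $Z$ a minimum less than $T_1$, say at $(t_0,x_0)$. By hypothesis $x_0\ne z$. Replace $d(x,z)$ by its majorant $d(x,z')+d(z',z)$, where $z'$ is close to $x_0$ on a minimizing geodesic from $x_0$ to $z$. The new function is smooth near $(t_0,x_0)$ and still has a minimum on $Z$ there. This contradicts Lemma \ref{normal}.

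Let $\mathcal K$ be the compact set containing the supports of $\psi$. We have shown that $\{0\}\times\mathcal K$ is quiet. For a suitable $\tau=\alpha\ell$, the entire $L^2(\mathcal K)$ valued function $v=S_\tau u$ is thus $O(e^{-c\ell})$ on a real interval about $0$. It also satisfies $\norm{v(z)}\le Ce^{\tau|z|^2/2}$. By the two constants theorem, $v=O(e^{-c'\ell})$ on a small disc $|z|\le r$.

Let $q=\lfloor L\rfloor$ and $p(x)=e^{-x}\sum_{i<q}x^i/i!$. On $\mathcal K$,
\[
p(-\Delta_j/2\tau)w=\sum_{i<q}\frac{(-1)^iv^{(2i)}(0)}{(2\tau)^i\,i!}.
\]
By Cauchy's estimates the $i$th term is at most $C(i/\tau r^2)^ie^{-c'\ell}$. Since $L=o(\tau)$, the sum is negligible.

On the other hand, $0\le1-p(x)\le\min(1,x^q/q!)$ for $x\ge0$. For $x\le(AL)^2/2\tau$ this is at most $(CL/\tau)^q$, which is negligible. So $1-p(-\Delta_j/2\tau)$ maps band limited sequences to negligible ones. This operator is self-adjoint, and the proposition follows.
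\end{proof}

\section{Instability at smooth wave speeds}

In this section we prove Theorem \ref{unstable}. Here $\Delta$ is the flat Laplacian and $x_0=0$. The hypothesis is an open condition. We may therefore assume that $e^{i\zeta\cdot x}$ is a function on $\T$, and that the hypothesis holds for compact sets $\mathcal D_1\subset\mathcal D_2\subset S^{n-1}$, where $\mathcal D_1$ is a neighborhood of $\mathcal D$ and $\mathcal D_2$ is a neighborhood of $\mathcal D_1$. Put
\[
\Sigma_i=\{(\tau,\tau e);\ \tau\in\R,\ e\in\mathcal D_i\}.
\]
Outside $\Sigma_2$, the distance from $(\tau,\xi)$ to $\Sigma_1$ is at least $\kappa|(\tau,\xi)|$ for some $0<\kappa<1$.

Let $B$ have a small radius $r$. Define $\mathcal N$ by the condition
\[
\sum_\xi(1+|\xi|)\,|\widehat{\rho-1}(\xi)|<\eta^2,\qquad\eta=\frac{\kappa}{100(T+1)}.
\]
Fix $\rho\in\mathcal N$ and $a\in C_0^\infty(B)$ with $a(0)=1$, and put
\[
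\varrho(x,y)=\rho(x)+m^{-k-1}a(x)\cos y,\qquad\rho_\alpha(x)=\varrho(x,m\zeta\cdot x+\alpha).
\]
We will take $\rho_m^+=\rho_0$ and $\rho_m^-=\rho_\pi$.

Let $H$ be a source supported in $0\le t\le T$ and within distance $r$ of $\p M$, with $\norm H_{H^{-1}}\le1$. The forward solution of $(\rho_\alpha\p_t^2-\Delta)u_\alpha=H$ on $\T$ has the form $u_\alpha(t,x)=Y(t,x,m\zeta\cdot x+\alpha)$, where
\[
(\varrho\,\p_t^2+\mathcal A)Y=H,\qquad\mathcal A=-(\nabla_x+m\zeta\p_y)^2\ge0 .
\]
Let $T_0=T-d(0,\p M)$, and let $\chi_0\in C_0^\infty(-r,T_0+3r)$ equal one on $[0,T_0+2r]$.

\begin{lemma}\label{cone}
If $r$ is small, the Fourier transform of $\chi_0aY$ in $(t,x)$, with values in $L^2_y$, is polynomially bounded and is rapidly decreasing outside $\Sigma_2$. The bounds are uniform in $H$ and in large $m$.
\end{lemma}

\begin{proof}
Let $u$ be the forward solution with unit speed. Let $\chi_1\in C_0^\infty(-2r,T_0+4r)$ equal one on $[-r,T_0+3r]$. For $t\in\supp\chi_0$ we have $Y=u+Y'$, where $Y'$ is the forward solution with the source $F=-\chi_1(\varrho-1)\p_t^2u$.

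The singularities of $u$ travel along lines. If $r$ is small, those over $\supp\chi_1\times\bar B$ have directions in the interior of $\mathcal D_1$. So the transforms of $\chi_0au$ and $F$ are polynomially bounded and decrease rapidly outside any conic neighborhood of $\Sigma_1$, uniformly in $H$ and $m$. Let $\Sigma$ be such a neighborhood, so narrow that its distance from any $(\tau,\xi)\notin\Sigma_2$ is at least $\kappa|(\tau,\xi)|/2$.

Fix $p$, let $\lambda$ be large, and put
\[
\gamma=\eta p\log\lambda,\qquad z=\gamma+i\tau,\qquad w(\tau,\xi)=\lambda^{p\min(1,\,\dist((\tau,\xi),\Sigma)/\lambda)}.
\]
Taking the real part of $\bar z((z^2\varrho+\mathcal A)f,f)$, we get $\norm{(z^2\varrho+\mathcal A)^{-1}}\le2/(\gamma|z|)$ on $L^2_{x,y}$. The multiplier $w=w(\tau,D_x)$ commutes with $\mathcal A$, and Young's inequality gives
\[
\norm{w\varrho w^{-1}-\varrho}\le\sum_\xi\sup_y|\hat\varrho(\xi,y)|\,\big(\lambda^{p\min(1,|\xi|/\lambda)}-1\big)\le\frac{3\eta^2p\log\lambda}\lambda .
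\]
For the last step, split the sum at $|\xi|=\lambda^{1/2}$.

For $|\tau|\le3\lambda$ this error, multiplied by $z^2$, can be absorbed. So the Laplace transforms satisfy $\norm{w\hat Y'(z)}\le C\norm{w\hat F(z)}$. The right-hand side is at most $C_p\lambda^C$ with $C$ independent of $p$. Indeed, $w=1$ on $\Sigma$, $w\le2$ for $|(\tau,\xi)|\le\lambda^{1/2}$, and elsewhere $\hat F$ decreases rapidly.

Now write $\chi_0Y'=(\chi_0e^{\gamma t})(e^{-\gamma t}Y')$. The transform of the first factor has $L^1$ norm $O(\lambda^{1+\eta p(T+1)})$, and its part in $|\tau|\ge\kappa\lambda/4$ contributes $O(\lambda^{-\infty})$. Hence, outside $\Sigma_2$ and for $\lambda\le|(\tau,\xi)|\le2\lambda$, the transform of $\chi_0Y'$ is
\[
O\big(\lambda^{C+\eta p(T+1)-\kappa p/4}\big).
\]
Since $p$ is arbitrary, this is rapid decay. The argument applies equally with a slightly smaller set in place of $\mathcal D_2$, and shows rapid decay at every fixed positive angular distance greater than $\kappa/4$ from $\Sigma$. This leaves room for the multiplication by $a$.
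\end{proof}

In the choice of $\kappa$ and in Lemma \ref{cone}, $\Sigma_2$ is to be thickened to a closed conic neighborhood of itself in $\R^{1+n}$. We take this neighborhood so narrow that
\begin{equation}\label{noscatter}
(\tau,\xi),(\tau,\xi')\in\Sigma_2,\quad\xi+\xi'\in\R\zeta\quad\Longrightarrow\quad\tau=0,\ \xi=\xi'=0.
\end{equation}
This is possible by the hypothesis on $\mathcal D_2$ and compactness.

\begin{proof}[Proof of Theorem \ref{unstable}]
Fix $\alpha_0$. Let $u$ and $v$ be the forward and backward solutions in $M$ for $\rho_{\alpha_0}$, with smooth Dirichlet data $f$ and $f'$ of unit $L^2$ norm. Green's formula gives
\[
(\p_\alpha\Lambda_{\rho_\alpha}f,f')=\int_0^T\!\!\int_M\p_\alpha\rho_\alpha\,\p_t^2u\;v\,dx\,dt\qquad\text{at }\alpha=\alpha_0 .
\]
Let $\chi$ vanish near $\p M$ and equal one in $M$ at distance greater than $r$ from $\p M$. Then $\chi u$ and $\chi v$ solve the equation on $\T$ with the sources $H=-[\Delta,\chi]u$ and $H'=-[\Delta,\chi]v$. These are bounded in $H^{-1}$, since $u$ and $v$ are bounded in $L^2$ by \cite{LLT}.

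Keep $H$ and $H'$ fixed, and let $u_\alpha$ and $v_\alpha$ be the corresponding forward and backward solutions on $\T$. Put
\[
I(\alpha)=\int_0^T\!\!\int_\T\p_\alpha\rho_\alpha\,\p_t^2u_\alpha\,v_\alpha\,dx\,dt=-\p_\alpha(u_\alpha,H').
\]
We need to estimate $I(\alpha_0)$. The function $I$ has mean zero. If $Y$ and $\tilde Y$ are the lifts of $u_\alpha$ and $v_\alpha$, its $l$th Fourier coefficient is
\[
\frac1{2\pi}\iiint e^{ilm\zeta\cdot x-ily}\,\p_y\varrho\;\p_t^2Y\,\tilde Y\,dy\,dx\,dt .
\]
By finite speed of propagation we may insert the factors $\chi_0(t)$ and $\chi_0(T-t)$. Lemma \ref{cone} applies to $Y$. After time reversal it applies to $\tilde Y$, with $a$ replaced by a cutoff in $B$ that equals one on $\supp a$.

By Plancherel's theorem, the integral pairs the frequency $(\tau,\xi)$ of $Y$ with the frequency $(-\tau,\xi')$ of $\tilde Y$, where $\xi+\xi'=-lm\zeta$. By \eqref{noscatter} and compactness, one of $(\tau,\xi)$ and $(\tau,\xi')$ has distance at least $c|(\tau,\xi,\xi')|$ from $\Sigma_2$. So for $l\ne0$ the coefficient is $O(|lm|^{-\infty})$. Therefore $I(\alpha_0)=O(m^{-\infty})$ uniformly, and integration over $\alpha_0\in[0,\pi]$ proves (i).

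Expanding the solutions to second order in the amplitude $m^{-k-1}$ and using energy estimates, we get
\[
\norm{\Lambda_{\rho_m^+}+\Lambda_{\rho_m^-}-2\Lambda_\rho}_3\le Cm^{-2k-2}.
\]
Together with (i), this gives $\norm{\Lambda_{\rho_m^+}-\Lambda_\rho}_3\le C\norm{\rho_m^+-\rho}_{L^\infty}^2$. Any $C^\infty$ neighborhood of $\rho$ contains $\rho_m^+$ when $k$ and $m$ are large. Hence $\theta\le1/2$.

Finally, let $\mathcal E_i$ be the set of $\rho\in\mathcal N$ such that $\norm{\tilde\rho-\rho}_{L^\infty}\le i\norm{\Lambda_{\tilde\rho}-\Lambda_\rho}_3^{1/i}$ for all $\tilde\rho\in\mathcal N$ with $\norm{\tilde\rho-\rho}_{C^i}<1/i$. The map $\rho\mapsto\Lambda_\rho$ is continuous for $\norm\cdot_3$, so $\mathcal E_i$ is closed in $\mathcal N$. If $\rho$ were an interior point of $\mathcal E_i$, then $\rho_m^\pm\in\mathcal E_i$ for large $k$ and $m$, contrary to (i). So the complement of $\bigcup_i\mathcal E_i$ is residual.
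\end{proof}

\section*{Appendix: Extension across the boundary}

We prove Lemma \ref{extension}. The first step follows the boundary determination of \cite[Section 3]{SU}, here with a density and a weaker norm.

After a pullback we may assume that $G_j$ and $G$ have the same boundary normal coordinates $(x',x_n)$. Let $\varrho=\mu\sqrt{\det g}$. Take $f=e^{i\lambda(t+\xi\cdot x')}\chi(t,x')$, where $|\xi|$ is small and $\chi$ has small support near $t=0$. On the set where $\chi=1$, geometric optics gives the flux
\[
\Lambda_Gf=-e^{i\lambda(t+\xi\cdot x')}\varrho\Big(\sum_{l=0}^{k_1}\lambda^{1-l}b_{1-l}(x',\xi)+O(\lambda^{-k_1})\Big)dx'.
\]
The remainder is uniform over the media under consideration if $k$ is large. The Riccati equation for the outgoing factor of the wave operator gives $b_1^2=|\xi|_g^2-1$ and, for $l\ge1$,
\[
b_{1-l}=-(-2b_1)^{1-l}\Big(\frac12\p_n^l\log\varrho+\frac{\p_n^l|\xi|_g^2}{4b_1^2}\Big)+T_l,
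\]
where $T_l$ contains normal derivatives of $G$ only of order less than $l$.

We have $\norm f_{H^s}\le C\lambda^s$. Choose $\lambda$ successively as small negative powers of $D_j^{\,j}$. We find that the coefficients $\varrho b_{1-l}$ of the two media differ in $L^2$ by at most a positive power of $D_j^{\,j}$. By interpolation, so do the finitely many tangential derivatives that are needed.

At each order $l\ge0$, the value $\xi=0$ determines $\p_n^l\varrho$, and finitely many other values of $\xi$ then determine $\p_n^lg$. Any positive power of $D_j^{\,j}$ is $o(\delta^9)$. Hence
\[
\p_n^l(G_j-G)=O(\delta^9)\quad\text{in }C^{k_1}(\p M),\qquad l\le k_1.
\]
Subtract from $G_j$ the corresponding Taylor polynomial in $x_n$, multiplied by a fixed cutoff. The resulting medium $G_j'$ extends by $G$ to a $C^{k_1}$ medium on $N$.

Let $\psi\in C_0^\infty(O)$, $u=E(t)\psi$ and $s_0=s+4$. Let $v$ solve \eqref{wave} for $G_j$ with $f=u|_{(0,T)\times\p M}$. The function that equals $v$ in $M$ and $u$ in $O$ has no jump on $\p M$, and its initial data are $(\psi,0)$. It solves the wave equation for $G_j'$ with a source made of $(\Delta_{G_j}-\Delta_{G_j'})v$ in $M$ and of the jump of the flux on $\p M$. Both terms are $O(\delta^9)\norm\psi_{H^{s_0}}$ in $L^2((0,T);H^{-1}(N))$. The energy estimate in $L^2\times H^{-1}$ proves the lemma for $G_j'$.

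\begin{thebibliography}{99}
\bibitem{AKKLT} M. Anderson, A. Katsuda, Y. Kurylev, M. Lassas and M. Taylor, Boundary regularity for the Ricci equation, geometric convergence, and Gel'fand's inverse boundary problem, Invent. Math. 158 (2004).
\bibitem{AG} V. Arnaiz and C. Guillarmou, Stability estimates in inverse problems for the Schr\"odinger and wave equations with trapping, arXiv:2106.11167.
\bibitem{BZ} G. Bao and H. Zhang, Sensitivity analysis of an inverse problem for the wave equation with caustics, J. Amer. Math. Soc. 27 (2014).
\bibitem{Bel} M. Belishev, An approach to multidimensional inverse problems for the wave equation, Dokl. Akad. Nauk SSSR 297 (1987).
\bibitem{BK} M. Belishev and Y. Kurylev, To the reconstruction of a Riemannian manifold via its spectral data (BC-method), Comm. Partial Differential Equations 17 (1992).
\bibitem{BKL} R. Bosi, Y. Kurylev and M. Lassas, Reconstruction and stability in Gel'fand's inverse interior spectral problem, arXiv:1702.07937.
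\bibitem{BILL} D. Burago, S. Ivanov, M. Lassas and J. Lu, Quantitative stability of Gel'fand's inverse boundary problem, arXiv:2012.04435.
\bibitem{Car} C. C\^arstea, H\"older stability from exact uniqueness for finite-dimensional analytic inverse problems, arXiv:2605.06354.
\bibitem{COV} C. Conca, R. Orive and M. Vanninathan, On Burnett coefficients in periodic media, J. Math. Phys. 47 (2006).
\bibitem{Hor} L. H\"ormander, The Analysis of Linear Partial Differential Operators I, Springer, 1983.
\bibitem{KKL} A. Katchalov, Y. Kurylev and M. Lassas, Inverse Boundary Spectral Problems, Chapman \& Hall/CRC, 2001.
\bibitem{KRS} H. Koch, A. R\"uland and M. Salo, On instability mechanisms for inverse problems, Ars Inven. Anal. (2021).
\bibitem{LLT} I. Lasiecka, J.-L. Lions and R. Triggiani, Nonhomogeneous boundary value problems for second order hyperbolic operators, J. Math. Pures Appl. 65 (1986).
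\bibitem{LL} C. Laurent and M. L\'eautaud, Quantitative unique continuation for operators with partially analytic coefficients. Application to approximate control for waves, J. Eur. Math. Soc. 21 (2019).
\bibitem{Lin} Y.-H. Lin, The anisotropic Calder\'on problem: rigidity near the Euclidean metric, arXiv:2609.17261.
\bibitem{LO} S. Liu and L. Oksanen, A Lipschitz stable reconstruction formula for the inverse problem for the wave equation, arXiv:1210.1094.
\bibitem{Lu} J. Lu, Stability of Gel'fand's inverse interior spectral problem for Schr\"odinger operators, arXiv:2507.15560.
\bibitem{Mon} C. Montalto, Stable determination of a simple metric, a covector field and a potential from the hyperbolic Dirichlet-to-Neumann map, arXiv:1205.6425.
\bibitem{Mor} V. Moretti, Proof of the symmetry of the off-diagonal heat-kernel and Hadamard's expansion coefficients in general $C^\infty$ Riemannian manifolds, Comm. Math. Phys. 208 (1999).
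\bibitem{MS} S. Mu\~noz-Thon and P. Stefanov, Local rigidity of conformally Euclidean metrics for the anisotropic Calder\'on problem, arXiv:2609.13400.
\bibitem{SU} P. Stefanov and G. Uhlmann, Stable determination of generic simple metrics from the hyperbolic Dirichlet-to-Neumann map, Int. Math. Res. Not. (2005).
\bibitem{SUV} P. Stefanov, G. Uhlmann and A. Vasy, On the stable recovery of a metric from the hyperbolic DN map with incomplete data, arXiv:1505.02853.
\bibitem{Tat} D. Tataru, Unique continuation for solutions to PDE's; between H\"ormander's theorem and Holmgren's theorem, Comm. Partial Differential Equations 20 (1995).
\end{thebibliography}

\end{document}
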